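\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,times}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{A Local--Global Principle for Homogeneous Progressions and the Modular Erd\H{o}s Discrepancy Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H{o}s asked whether the sums $f(d)+f(2d)+\dots+f(nd)$ are unbounded for every $\pm1$ sequence $f$. The bound $2$ was ruled out by computer in 2014, and every bound by Tao in 2015. Tao's theorem left open the stronger modular conjecture of Kalai, that for any sequence of non-zero residues modulo a prime these sums take every value. We prove this conjecture, and its extension to units modulo any integer. We also prove Gowers's conjecture that the sums are dense modulo $1$ when $f$ takes finitely many values, all irrational. Both results come from a local--global principle: a set of patterns can be avoided on all homogeneous progressions by a finite colouring of the positive integers if, and only if, it can be avoided almost everywhere by a measurable colouring of the profinite integers. Finally, we show that every $\pm1$ sequence has unbounded discrepancy even when $d$ must be a prime or a power of $2$.
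\end{abstract}

\section{Introduction}
A basic question of discrepancy theory is which irregularities every colouring of the integers must show on arithmetic progressions. If all progressions are allowed, much is known. Van der Waerden's theorem gives monochromatic progressions of every length, and Roth's theorem~\cite{Roth} gives an imbalance of order $N^{1/4}$ in any two-colouring of $\{1,\dots,N\}$.

For the \emph{homogeneous} progressions $d,2d,3d,\dots$ there is no van der Waerden theorem, because colourings built from Dirichlet characters avoid long monochromatic runs. Erd\H{o}s~\cite{Erdos} conjectured that the sums
$$
s(n,d)=f(d)+f(2d)+\dots+f(nd)
$$
are nevertheless unbounded for every $\pm1$ sequence $f$. This is the \emph{Erd\H{o}s discrepancy problem} (EDP). Konev and Lisitsa~\cite{KL} used SAT solvers to show that the longest sequence with all sums at most $2$ in absolute value has $1160$ terms. Tao~\cite{Tao} then proved the conjecture, even for unit vectors in a Hilbert space. His proof reduces the problem to multiplicative functions by Fourier analysis, and applies a correlation estimate~\cite{TaoChowla} that rests on the work of Matom\"aki and Radziwi\l\l~\cite{MR}.

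The Polymath5 project~\cite{Polymath} produced several strengthenings of the EDP, which are surveyed by Gowers~\cite[Section~3.2]{Gowers}. Kalai's \emph{modular conjecture} says that if $f$ takes non-zero values in $\Z/p\Z$, with $p$ prime, then the sums $s(n,d)$ take every value. Gowers suggested the same statement for units modulo any integer. He also conjectured that the sums are dense modulo $1$ whenever $f$ takes values in a finite set of irrationals. Each of these statements contains the EDP as the case of two opposite values. In general, however, omitting a residue or an arc places no bound on a norm of the sums, so Tao's reduction does not apply. To our knowledge all three statements have remained open.

In this article we prove them, as cases of one theorem about abelian groups (Theorem~\ref{th:groups}). The main step is a substitute for van der Waerden's theorem (Theorem~\ref{th:model}). It says that the only obstructions to finding patterns on homogeneous progressions come from congruences, in the form of measurable colourings of the profinite integers. We also determine which sets of differences containing the primes force unbounded discrepancy (Theorem~\ref{th:primes}). All our results are qualitative. We do not settle the remaining quantitative question of Erd\H{o}s, whether discrepancy must grow logarithmically.

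Two ingredients are borrowed. The passage from homogeneous progressions to arbitrary progressions with prime difference is a version of Tao's entropy decrement argument~\cite{TaoChowla}, in the dyadic form of Tao and Ter\"av\"ainen~\cite{TT}. The use of nilsystems to analyse such progressions follows Frantzikinakis and Host~\cite{FH}, whose work on the Liouville function is the closest to ours in method. The new steps are the extraction of a profinite colouring from an arbitrary one, and a rigidity property of profinite colourings (Proposition~\ref{prop:isolated}).

Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:encoding} proves the local--global principle and the rigidity property. Section~\ref{sec:results} derives the discrepancy theorems, and Section~\ref{sec:conclusions} lists what remains open. Three technical proofs are given in the appendix.

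\section{Preliminaries}\label{sec:prelim}
This section has three parts. We define patterns on homogeneous progressions, introduce a dynamical system that records them, and recall two theorems of ergodic theory.

Throughout, $A$ is a finite alphabet, $\N=\{1,2,\dots\}$, $p$ denotes a prime, and $e(t)=e^{2\pi it}$.

\subsection{Words on Homogeneous Progressions}
Let $f:\N\to A$. A word $w=w_1\dots w_L$ \emph{occurs along $d$} if for some $k\ge1$ we have $w_j=f((k+j)d)$ for all $1\le j\le L$. We write $\cW(f)$ for the set of words that occur along some $d$.

Let $K=\varprojlim\Z/n\Z$ be the ring of profinite integers and $U$ its group of units. Each carries its Haar probability measure, and $|E|$ denotes the measure of a set $E\subseteq K$. A function on $K$ is \emph{periodic} if, for some $Q$, it agrees almost everywhere with a function of $u\bmod Q$. We always use that representative.

For a measurable $g:K\to A$, a word $w$ of length $L$ and $b\in K$, put
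$$
\beta_w(b)=|\{u\in K: g(u+jb)=w_j\text{ for }1\le j\le L\}|.
$$
Translation is continuous in $L^1(K)$, so $\beta_w$ is continuous. The \emph{language} $\cL(g)$ is the set of words $w$ with $\int_U\beta_w(b)\,db>0$. Every word in $\cL(g)$ can be extended to the right within $\cL(g)$. We write $g^{(d)}(u)=g(du)$.

\begin{example}\label{ex:bcc}
Let $f(n)$ be $+1$ or $-1$ according to whether the last non-zero ternary digit of $n$ is $1$ or $2$. This sequence has logarithmic discrepancy~\cite{BCC}, and no homogeneous progression contains four consecutive equal terms. The same rule defines a function $g$ almost everywhere on $K$. This $g$ is not periodic, and $\cL(g^{(d)})\subseteq\cW(f)$ for every $d$.

Observe that $f(3^k+j)=f(2\cdot3^k+j)$ for $0<|j|<3^k$, whereas $f(3^k)\ne f(2\cdot3^k)$. So $f$ contains pairs of long words that differ only in the middle letter. Changing that letter shifts all later partial sums relative to the earlier ones. We shall see that every non-periodic measurable colouring of $K$ has such pairs.
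\end{example}

\subsection{The Space of Admissible Colourings}
Let $\Omega=A^{\Z}\times K$, with points $x=(\omega,u)$, and let $T(\omega,u)=((\omega_{j+1})_j,u+1)$. One can think of $x$ as giving colour $\omega_j$ to $u+j$. Under any $T$-invariant probability measure, $u$ is uniformly distributed on $K$. For a measurable $g:K\to A$ let $\nu_g$ be the law of $((g(u+j))_j,u)$.

Given $f$, let $X$ be the set of $x\in\Omega$ such that
$$
\omega_{i+d}\,\omega_{i+2d}\dots\omega_{i+Ld}\in\cW(f)
\quad\text{whenever } d,L\in\N,\ i\in\Z\text{ and }u+i\in dK.
$$
This set is closed and invariant. Extend $f$ arbitrarily to $\Z$, and let $X_f$ be the set of limit points of $T^n(f,0)$ as $n\to\infty$. Then $X_f$ is a non-empty closed invariant subset of $X$. Directly from the definition, $X$ is also closed under dilation:
\begin{equation}\label{eq:dilate}
(\omega,u)\in X\text{ and }u\in dK\quad\text{imply}\quad((\omega_{jd})_j,u/d)\in X.
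\end{equation}

\subsection{Ergodic Averages along the Primes}
A \emph{nilsystem} is a compact quotient $Z=G/\Gamma$ of a nilpotent Lie group by a discrete subgroup, with Haar measure and the translation $T$ by some $\alpha\in G$. If it is ergodic, we may assume that $G$ is generated by $\alpha$ and the identity component $G^0$. Let $Z_0$ be the component of the base point and $Q$ the number of components. The components are then $Z_j=T^jZ_0$ for $j\in\Z/Q\Z$, and every positive power of $T^Q$ is ergodic on each of them~\cite[Chapter~11]{HKbook}.

The first theorem combines the structure theorem of Host and Kra~\cite{HK} with the comparison of primes and integers in~\cite{FHK,WZ}, which uses~\cite{GT,GTmob,GTZ}. See also~\cite[Section~4 and Appendix~A]{FH}. Averages are limits of Ces\`aro means.

\begin{theorem}\label{th:HK}
Every ergodic system $(X,\nu,T)$ has a factor $\cZ$ with the following properties. It contains all eigenfunctions, and it is generated by an increasing sequence of factors isomorphic to ergodic nilsystems. For bounded measurable $\phi_0,\dots,\phi_L$ put $I(n)=\int\prod_{j=0}^L\phi_j\circ T^{jn}\,d\nu$. Then
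\begin{enumerate}
\item[(i)] the average $\Lambda(\phi_0,\dots,\phi_L)$ of $I(p)$ over the primes exists;
\item[(ii)] it is unchanged if each $\phi_j$ is replaced by $\mathbb{E}(\phi_j\mid\cZ)$;
\item[(iii)] it is the limit, as $y\to\infty$, of the average of $I(n)$ over the $n\in\N$ with no prime factor below $y$.
\end{enumerate}
\end{theorem}

For the second theorem let $Z=G/\Gamma$ be an ergodic nilsystem as above, let $G=G_1\supseteq G_2\supseteq\dots$ be the lower central series, and let $L\ge1$. The \emph{Hall--Petresco group} $\tilde G$ consists of the sequences
$$
\Big(\gamma_0\,\gamma_1^{\,j}\,\gamma_2^{\binom j2}\cdots\Big)_{0\le j\le L}
\qquad(\gamma_0\in G,\ \gamma_i\in G_i).
$$

\begin{theorem}[{\cite{Ziegler}, \cite[Section~5]{BHK}}]\label{th:HP}
The set $\tilde G$ is a closed subgroup of $G^{L+1}$, and the orbit $\tilde Z\subseteq Z^{L+1}$ of the base point under $\tilde G$ is a nilmanifold. The maps $T\times\dots\times T$ and $\mathrm{id}\times T\times\dots\times T^L$ generate a minimal action of $\Z^2$ on $\tilde Z$.
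\end{theorem}

We also use the fact that a minimal action of $\Z^2$ by translations on a nilmanifold is uniquely ergodic~\cite{Leibman}.

\section{Profinite Encoding of the Discrepancy Problem}\label{sec:encoding}
We first show that a word forbidden on homogeneous progressions is rare on all progressions with prime difference, wherever they start. The proof is in Appendix~\ref{sec:proofs}.

\begin{proposition}\label{prop:entropy}
Let $\nu$ be an invariant probability measure on $\Omega$, let $w$ be a word of length $L$, and let $M\in\N$. Put
$$
B_p=\{(\omega,u): u\in MK,\ \omega_p\omega_{2p}\dots\omega_{Lp}=w\}.
$$
If $\nu(B_p\cap\{u\in pK\})=0$ for all $p\nmid M$, then $\sum_p\nu(B_p)/p<\infty$.
\end{proposition}

\begin{corollary}\label{cor:graph}
If $g:K\to A$ is measurable and $w\in\cL(g)$ has length $L$, then for some $p$ the event that $u\in pK$ and $\omega_p\dots\omega_{Lp}=w$ has positive $\nu_g$-measure.
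\end{corollary}
\begin{proof}
For $M=1$ we have $\nu_g(B_p)=\beta_w(p)$. As $\beta_w$ is continuous, the prime number theorem for progressions shows that its average over the primes is $\int_U\beta_w>0$. So $\sum_p\nu_g(B_p)/p$ diverges, and the hypothesis of Proposition~\ref{prop:entropy} must fail.
\end{proof}

Next, progressions with prime difference in a nilsystem can imitate a periodic sequence of typical points. Density points are meant in the sense of Lebesgue, in any smooth chart. This proof is also in the appendix.

\begin{proposition}\label{prop:nil}
Let $Z$ be an ergodic nilsystem with $Q$ components. Let $Y\subseteq Z$ have full measure, and let $\phi$ be bounded and measurable with $\int\phi<c$. There is a $Q$-periodic sequence of points $z_j\in Y\cap Z_j$ such that $\frac1Q\sum_{j=1}^Q\phi(z_j)<c$ and the following holds. If $L\ge1$ and $z_j$ is a density point of a measurable set $V_j\subseteq Z_j$ for $0\le j\le L$, then $\Lambda(1_{V_0},\dots,1_{V_L})>0$.
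\end{proposition}

Fix $f$, and hence $X$. We call a periodic $g:K\to A$ \emph{$\delta$-admissible} if some ergodic invariant probability measure $\nu$ on $X$ satisfies $\nu(\omega_0\ne g(u))\le\delta$. A small change to $g$ halves this error.

\begin{proposition}\label{prop:improve}
If $\delta>0$ and $g_0$ is $\delta$-admissible, then there is a $\delta/2$-admissible $g_1$ with $|\{g_1\ne g_0\}|\le9\delta$.
\end{proposition}
\begin{proof}
Let $\nu$ be a measure as in the definition, and put $F(x)=\omega_0$ and $\eps=\delta/16$.

\emph{Passing to the factor $\cZ$.} Let $F^*(x)$ be the first letter $a$ that maximises $\mathbb{E}(1_{F=a}\mid\cZ)(x)$. Then
\begin{equation}\label{eq:star}
1_{F^*=a}\le\#A\cdot\mathbb{E}(1_{F=a}\mid\cZ)\qquad(a\in A).
\end{equation}
The characters of $u$ are eigenfunctions, so $u$ is $\cZ$-measurable. Wherever $F^*\ne g_0(u)$, the conditional probability that $F\ne g_0(u)$ is at least $1/2$. Hence $\nu(F^*\ne g_0(u))\le2\delta$.

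Let $Q\in\N$, and let $w$ be a word of length $L$. We claim that if
\begin{equation}\label{eq:positive}
\Lambda(1_{u\in QK},1_{F^*=w_1},\dots,1_{F^*=w_L})>0,
\end{equation}
then some point of $X$ has $u\in QK$ and $\omega_1\dots\omega_L=w$. Suppose there is no such point. By \eqref{eq:dilate}, Proposition~\ref{prop:entropy} applies with $M=Q$. So the average of $\nu(B_p)$ over the primes, which exists by Theorem~\ref{th:HK}(i), is zero. By Theorem~\ref{th:HK}(ii) and \eqref{eq:star}, the left side of \eqref{eq:positive} is zero too. This proves the claim.

\emph{Choosing $g_1$.} Take a nilsystem factor $\pi:X\to Z$ and a measurable $F':Z\to A$ with $\nu(F^*\ne F'\circ\pi)\le\eps$. In an ergodic system, an eigenfunction that is not orthogonal to a factor is measurable with respect to it. So by going far enough along the sequence of nilsystem factors, we can arrange that $u$ modulo the period of $g_0$ is a function of $\pi(x)$.

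Let $Q$ be the number of components of $Z$. Since all powers of $T^Q$ are ergodic on each component, the period of $g_0$ divides $Q$. The index of the component of $\pi(x)$ differs from $u\bmod Q$ by an invariant function, that is, by a constant. After composing $\pi$ with a power of $T$ and adjusting $F'$, we may assume that $\pi(x)\in Z_{u\bmod Q}$.

Let $\psi(z)$ be the conditional probability that $F^*\ne F'(z)$ given $\pi=z$. For $z\in Z_j$ let $\chi(z)$ be $1$ if $F'(z)\ne g_0(j)$, and $0$ otherwise. Then $\int\psi\le\eps$ and $\int\chi\le3\delta$. Partition $Z$ into finitely many cells according to the component, the value of $F'$ and the value of $\lfloor\psi/\eps\rfloor$. Let $Y$ be the set of points that are density points of their own cell; it has full measure.

Apply Proposition~\ref{prop:nil} with $\phi=\psi/\eps+\chi/(3\delta)$ and $c=3$. We obtain points $z_j$ with
$$
\frac1Q\sum_{j=1}^Q\psi(z_j)<3\eps,\qquad\frac1Q\sum_{j=1}^Q\chi(z_j)<9\delta.
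$$
Define $g_1(u)=F'(z_{u\bmod Q})$. The second inequality gives $|\{g_1\ne g_0\}|<9\delta$.

\emph{Admissibility of $g_1$.} Let $L$ be a multiple of $Q$, let $V_j$ be the cell of $z_j$, and put
$$
\Pi_p=\{x:\pi(T^{jp}x)\in V_j\text{ for }0\le j\le L\}\subseteq\{u\in QK\}.
$$
By Proposition~\ref{prop:nil}, $\nu(\Pi_p)$ has positive average over the primes. The set $\Pi_p$ is $\pi$-measurable, and $F'=g_1(j)$ on $V_j$. Therefore
$$
\nu\big(\Pi_p\cap\{F^*(T^{jp}x)\ne g_1(j)\}\big)=\int_{\Pi_p}\psi(\pi(T^{jp}x))\,d\nu\le(\psi(z_j)+\eps)\,\nu(\Pi_p).
$$
Sum over $1\le j\le L$ and apply Markov's inequality. On at least half of $\Pi_p$, the word $F^*(T^px)\dots F^*(T^{Lp}x)$ differs from $g_1(1)\dots g_1(L)$ in at most $8\eps L=\delta L/2$ places. So \eqref{eq:positive} holds for some word that is this close to $g_1(1)\dots g_1(L)$.

By the claim, there is $x_L\in X$ with $u\in QK$ and with $\omega_j=g_1(u+j)$ for all but at most $\delta L/2$ of the indices $1\le j\le L$. Take a weak limit of the measures $\frac1L\sum_{j\le L}\delta_{T^jx_L}$. It is an invariant measure on $X$, and it gives mass at most $\delta/2$ to the clopen set $\{\omega_0\ne g_1(u)\}$. One of its ergodic components does the same.
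\end{proof}

Iterating this step gives the local--global principle.

\begin{theorem}\label{th:model}
For every $f:\N\to A$ there is a measurable $g:K\to A$ such that
$$
\bigcup_{d\in\N}\cL(g^{(d)})\subseteq\cW(f).
$$
Conversely, for every measurable $g:K\to A$ there is an $f:\N\to A$ for which the reverse inclusion holds.
\end{theorem}
\begin{proof}
Any constant $g_0$ is $1$-admissible. Proposition~\ref{prop:improve} gives $2^{-k}$-admissible functions $g_k$, with measures $\nu_k$, such that $|\{g_{k+1}\ne g_k\}|\le9\cdot2^{-k}$. They converge almost everywhere to a function $g$, and $\eta_k=\nu_k(\omega_0\ne g(u))$ tends to $0$.

Consider a cylinder set that is disjoint from $X$ and involves $\omega_j$ only for $|j|\le L$. Its $\nu_g$-measure is at most $(2L+1)\eta_k$ for every $k$, and so is zero. Hence $\nu_g(X)=1$. By \eqref{eq:dilate}, $\nu_{g^{(d)}}(X)=1$ for every $d$. Corollary~\ref{cor:graph} and the definition of $X$ now give $\cL(g^{(d)})\subseteq\cW(f)$.

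For the converse, note that if $w\notin\cL(g^{(d)})$ then the function $\beta_w$ for $g^{(d)}$ vanishes on $U$ by continuity, and in particular at $b=1$. So almost every $u$ has the following property: whenever $u+i\in dK$ with $i\in\Z$, all the words $g(u+i+d)\dots g(u+i+Ld)$ lie in $\cL(g^{(d)})$. Choose such a point $u_n\in n!K$ for each $n$, and let $f$ be a pointwise limit of a subsequence of the functions $k\mapsto g(u_n+k)$.
\end{proof}

\subsection{Isolated Changes in Profinite Colourings}
We now show that the phenomenon of Example~\ref{ex:bcc} is general. For $\phi\in L^2(K)$ put
$$
\Av_n\phi(u)=\frac1n\sum_{j=1}^n\int_U\phi(u+jb)\,db.
$$
Since $-1\in U$, this is also the average over $0<|j|\le n$. The following estimates are proved in the appendix.

\begin{proposition}\label{prop:average}
\begin{enumerate}
\item[(i)] If $\int\phi=0$, then $\|\Av_n\phi\|_2\ll n^{-0.99}\|\phi\|_2$.
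\item[(ii)] If $S\subseteq K$ has measure $\Delta>0$ and $n=\lceil\Delta^{-2/3}\rceil$, then $n\langle1_S,\Av_n1_S\rangle=o(\Delta)$ as $\Delta\to0$, uniformly in $S$.
\end{enumerate}
\end{proposition}

The point is that one length $n$ serves two purposes. It is short enough for a line through a typical point of $S$ to miss the rest of $S$. It is also long enough, because $n^{-1.98}=o(\Delta)$, for that line to look typical.

\begin{proposition}\label{prop:isolated}
Let $g:K\to A$ be measurable, and let $\theta$ be a map from $A$ to another alphabet such that $\theta\circ g$ is not periodic. For every non-empty $w\in\cL(g)$ there are words $v,v'$ of equal length such that $wvw$ and $wv'w$ lie in $\cL(g)$, and $\theta(v)$ and $\theta(v')$ differ in exactly one position.
\end{proposition}
\begin{proof}
Let $\ell$ be the length of $w$, and put $\rho=\int_U\beta_w>0$ and $\eps=\rho^2/(1000\ell)$. Choose $g_0$, of some period $Q$, such that $E_0=\{g\ne g_0\}$ has measure at most $\eps$. For uniform $u$ and $b$, the word $g_0(u+b)\dots g_0(u+\ell b)$ equals $w$ with probability at least $\rho-\ell\eps\ge\rho/2$. So there is a set $U_0\subseteq U$ of measure at least $\rho/4$ such that, for each $b\in U_0$, the probability over $u$ is at least $\rho/4$.

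For $b\in U$ the points $u+jb$ run through all residues modulo $Q$. It follows that for all large $n$, all $b\in U_0$ and all $u$, the sequence $j\mapsto g_0(u+jb)$ has at least $\rho n/8$ copies of $w$ within each of $[-n,-1]$ and $[1,n]$.

As $\theta\circ g$ is not periodic, there are $t\in QK$ arbitrarily close to $0$ for which
$$
S=\{u:\theta(g(u+t))\ne\theta(g(u))\}
$$
has measure $\Delta>0$. Continuity of translation gives $\Delta\to0$ as $t\to0$. Put $n=\lceil\Delta^{-2/3}\rceil$ and $E=E_0\cup(E_0-t)$, so that $|E|\le2\eps$. Choose $u$ uniformly from $S$ and, independently, $b$ uniformly from $U$. Consider three events:
\begin{enumerate}
\item[(a)] $b\in U_0$;
\item[(b)] $u+jb\notin S$ for all $0<|j|\le n$;
\item[(c)] $u+jb\in E$ for fewer than $\rho n/(8\ell)$ indices $0<|j|\le n$.
\end{enumerate}
Event (a) has probability at least $\rho/4$. Event (b) fails with probability at most $2n\langle1_S,\Av_n1_S\rangle/\Delta$, which is $o(1)$ by Proposition~\ref{prop:average}(ii).

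By Proposition~\ref{prop:average}(i) and Chebyshev's inequality, the set where $\Av_n1_E>3\eps$ has measure $O(\eps^{-2}n^{-1.98})=o(\Delta)$. For $u$ outside this set, the expected number of indices in (c) is at most $6\eps n$. So (c) fails with probability at most $48\eps\ell/\rho+o(1)<\rho/8+o(1)$. Hence, for $t$ close enough to $0$, all three events hold with positive probability.

Suppose that they hold. Each index lies in at most $\ell$ copies of $w$. By (a) and (c), on each side of $0$ there is a copy of $w$ in $g_0(u+jb)$ none of whose points lies in $E$. At those points
$$
g(u+jb)=g_0(u+jb)=g_0(u+t+jb)=g(u+t+jb).
$$
So, from the first copy to the second, the sequences $g(u+jb)$ and $g(u+t+jb)$ read $wvw$ and $wv'w$. By (b) and the fact that $u\in S$, the words $\theta(v)$ and $\theta(v')$ differ exactly at $j=0$. There are only finitely many possible positions and words, so one outcome has positive probability. Its two words lie in $\cL(g)$.
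\end{proof}

\section{Results}\label{sec:results}
For a word $w$ over an abelian group, let
$$
\Sigma(w)=\{0,\ w_1,\ w_1+w_2,\ \dots,\ w_1+\dots+w_L\}.
$$
If $w$ occurs along $d$, then some translate of $\Sigma(w)$ consists of sums $s(n,d)$ with $n\ge1$. Our plan is to take a word for which $\Sigma(w)$ is maximal and then to enlarge it by an isolated change. The stabiliser of the maximal set plays a role similar to that of the group of essential values of a cocycle~\cite{Schmidt}.

\begin{theorem}\label{th:groups}
Let $H$ be an abelian group with a translation-invariant metric. Suppose that $f:\N\to H$ takes finitely many values and that all the sums $s(n,d)$ lie in a compact set. Then $f$ has a value $a$ with the following property. For every $\eps>0$ there are $d\in\N$ and $c\in H$ such that each of $c,\ c+a,\ c+2a,\dots$ is within $\eps$ of some $s(n,d)$.
\end{theorem}
\begin{proof}
Let $A$ be the range of $f$, and take $g$ from Theorem~\ref{th:model}. Call a letter \emph{essential} for $g^{(d)}$ if it is taken on a set of positive measure. Passing from $d$ to a multiple can only remove essential letters. Replace $g$ by a $g^{(d)}$ with the fewest essential letters. Then $\cL(g)\subseteq\cW(f)$, and all the functions $g^{(Q)}$ have the same set $A_0$ of essential letters.

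The sets $\Sigma(w)$ with $w\in\cL(g)$ lie in one compact set $C$. Their closure $\mathcal R$ in the Hausdorff metric is compact. It has an element $R$ that is maximal under inclusion: minimise $\sum_i2^{-i}\operatorname{dist}(c_i,R)$, where $(c_i)$ is dense in $C$. Choose non-empty words $w^i\in\cL(g)$ with $\Sigma(w^i)\to R$. By maximality,
\begin{equation}\label{eq:maximal}
\text{if }y^i\in\cL(g)\text{ begins with }w^i\text{ for each }i,\text{ then }\Sigma(y^i)\to R.
\end{equation}
Let $H_0$ be the closed subgroup of those $h$ with $R+h=R$. An isometry of a compact metric space into itself is onto, so $R+h\subseteq R$ already implies $h\in H_0$.

We claim that $g\bmod H_0$ is periodic. Otherwise Proposition~\ref{prop:isolated} gives words $w^iv^iw^i$ and $w^i\bar v^iw^i$ in $\cL(g)$, where $v^i$ and $\bar v^i$ differ modulo $H_0$ in exactly one position. Let $s_i,\bar s_i\in C$ be the sums of the letters of $w^iv^i$ and $w^i\bar v^i$. Since
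$$
s_i+\Sigma(w^i)\subseteq\Sigma(w^iv^iw^i),
$$
it follows from \eqref{eq:maximal} that every limit point of $(s_i)$ lies in $H_0$. The same is true of $(\bar s_i)$. On the other hand, $s_i-\bar s_i$ lies in one of the finitely many cosets $a-a'+H_0$ with $a,a'\in A$ and $a-a'\notin H_0$. These cosets are closed and miss $H_0$, a contradiction.

Let $Q$ be a period of $g\bmod H_0$. Then $g^{(Q)}$ is almost everywhere constant modulo $H_0$, so $A_0\subseteq a+H_0$ for any $a\in A_0$. Fix $k\ge0$, and extend each $w^i$ within $\cL(g)$ to length at least $k$. The $k$th partial sum of each extension lies in $ka+H_0$. By \eqref{eq:maximal}, $R$ meets $ka+H_0$, and so $ka\in R$.

For large $i$, every point of $R$ is within $\eps$ of $\Sigma(w^i)$. Since $w^i\in\cW(f)$, a translate $c+\Sigma(w^i)$ consists of sums along a single $d$.
\end{proof}

For $H=\Z$ the value $a$ must be $0$, and we recover Tao's theorem for $\pm1$ sequences. The choices $H=\Z/m\Z$ and $H=\mathbb{R}/\Z$ give the conjectures of Kalai and Gowers.

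\begin{corollary}\label{cor:modular}
For every $m\ge2$ there is an $N$ with the following property. If $f(1),\dots,f(N)$ are integers coprime to $m$, then for some $d$ the sums $s(n,d)$ with $nd\le N$ take every value modulo $m$.
\end{corollary}
\begin{proof}
If there were counterexamples for all $N$, a pointwise limit of their reductions modulo $m$ would be an infinite sequence of units for which no $d$ gives every residue. But in Theorem~\ref{th:groups}, with the discrete metric on $\Z/m\Z$, the value $a$ generates the group.
\end{proof}

\begin{corollary}\label{cor:irrational}
If $f$ takes values in a finite set of irrational numbers, then the sums $s(n,d)$ are dense modulo $1$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{th:groups} in $\mathbb{R}/\Z$, where the multiples of $a$ are dense.
\end{proof}

Our second application restricts the common difference. Its proof does not use nilsystems.

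\begin{theorem}\label{th:primes}
Let $D\subseteq\N$ contain all the primes. Then $\sup_{d\in D,\,n\in\N}|s(n,d)|=\infty$ for every $\pm1$ sequence if, and only if, $D$ contains a multiple of every power of $2$.
\end{theorem}
\begin{proof}
Suppose that no element of $D$ is divisible by $2^{k+1}$, and put $f(n)=(-1)^{\lfloor n/2^k\rfloor}$. If $d=2^rd'$ with $d'$ odd and $r\le k$, then $f((j+2^{k-r})d)=-f(jd)$. So $|s(n,d)|\le2^k$ for all $d\in D$.

For the other direction, suppose that $|s(n,p)|\le C$ for all $n$ and $p$. We find a $k$ such that $s(n,d)$ is unbounded whenever $2^k\mid d$. Call a word $w$ \emph{balanced} if $\Sigma(w)\subseteq[-2C,2C]$. Let $\nu$ be an ergodic invariant measure on $X_f$, and put $F(x)=\omega_0$. If $x\in X_f$ and $u\in dK$, then $\omega_d\dots\omega_{Ld}$ occurs along $d$. So Proposition~\ref{prop:entropy} applies, with $M=1$, to every unbalanced word.

We now use a Fourier argument of the kind introduced by Roth~\cite{Roth}. Let $\sigma$ be the spectral measure of $F$, and fix $L$. By the last paragraph, the averages of
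$$
\Big\|\sum_{j=1}^LF\circ T^{jp}\Big\|_2^2=\int\Big|\sum_{j=1}^Le(jp\xi)\Big|^2d\sigma(\xi)
$$
over the primes, taken with weights $1/p$, have upper limit at most $4C^2$. For irrational $\xi$ the corresponding averages of the integrand tend to $L$, by Vinogradov's theorem that $p\xi$ is equidistributed. By Fatou's lemma, $\sigma$ gives the irrationals mass at most $4C^2/L$. As $L$ is arbitrary, $\sigma$ is carried by the rationals. By ergodicity, each eigenfunction with a rational frequency is a multiple of a character of $u$. Hence $F=g(u)$ almost everywhere for some measurable $g$, and $\nu=\nu_g$.

By Corollary~\ref{cor:graph}, every word in $\cL(g)$ is balanced. Choose $w\in\cL(g)$ with $\#\Sigma(w)$ maximal. If $g$ were not periodic, Proposition~\ref{prop:isolated} would give words $wvw$ and $wv'w$ in $\cL(g)$ such that $wv$ and $wv'$ have different sums. One of these sums, say the sum $h$ of $wv$, is non-zero. Then $\Sigma(wvw)$ contains $\Sigma(w)\cup(h+\Sigma(w))$, which is larger than $\Sigma(w)$. So $g$ is periodic, with some period $2^kQ$ where $Q$ is odd.

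Let $2^k\mid d$. The $\pm1$ sequence $(g(jd))_j$ has odd period $Q$, so its partial sums are unbounded. Since $\nu_g(X_f)=1$, some point of $X_f$ has $u\in dQK$ and $\omega_j=g(j)$ for all $j$. Thus every initial segment of $(g(jd))_j$ occurs along $d$, and $s(n,d)$ is unbounded.
\end{proof}

In particular, the primes together with the powers of $2$ force unbounded discrepancy. This cannot be proved by a method that applies equally to unit vectors, as Tao's does: the sums of $f(n)=e(n/6)$ are bounded by $2$ along every prime power. Table~\ref{tab:results} collects the known and the new statements.

\begin{table}[t]\centering
\begin{tabular}{@{}llll@{}}
\toprule
Values of $f$ & Differences & The sums $s(n,d)$ & Source\\
\midrule
$\pm1$, or unit vectors & all & are unbounded & \cite{Tao}\\
units modulo $m$ & all & take every value & Corollary~\ref{cor:modular}\\
finitely many irrationals & all & are dense modulo $1$ & Corollary~\ref{cor:irrational}\\
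$\pm1$ & primes, powers of $2$ & are unbounded & Theorem~\ref{th:primes}\\
$\pm1$ & primes & can be bounded & Theorem~\ref{th:primes}\\
the unit circle & prime powers & can be bounded & $f(n)=e(n/6)$\\
\bottomrule
\end{tabular}
\caption{Sums along homogeneous progressions\label{tab:results}}
\end{table}

\section{Conclusions}\label{sec:conclusions}
Theorem~\ref{th:model} reduces every question about avoidable words on homogeneous progressions to a question about measurable colourings of the profinite integers. For questions about partial sums, Proposition~\ref{prop:isolated} reduces it further, to periodic colourings, and these are simple to analyse. Multiplicative functions play no part in either step.

The proofs give no useful estimates. The number $N$ in Corollary~\ref{cor:modular} is obtained by compactness. For each $m$ it can in principle be computed by a finite search, and the SAT methods of~\cite{KL} may be able to find it for small moduli. It would be interesting to have a bound for general $m$. The true growth rate of the discrepancy of $\pm1$ sequences also remains open.

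\appendix
\section{Proofs of Technical Results}\label{sec:proofs}
Each statement is recalled briefly before its proof.

\smallskip
\textsc{Proposition~\ref{prop:entropy}.} {\it If $\nu(B_p\cap\{u\in pK\})=0$ for all $p\nmid M$, then $\sum_p\nu(B_p)/p<\infty$.}
\begin{proof}
Let $\bH$ denote Shannon entropy under $\nu$. For $k\ge0$ put $n_k=(L+1)2^k$ and $O_k=(\omega_1,\dots,\omega_{n_k})$. Let $Y_k$ record $u$ modulo $M$ and modulo every prime up to $2^k$. Put
$$
h_k=\bH(O_k\mid Y_k)/n_k\in[0,\log\#A].
$$
The map $T$ permutes the values of $Y_k$, so invariance gives $\bH(O_{k+1}\mid Y_k)\le2\bH(O_k\mid Y_k)$. Hence the conditional mutual information $I_k$ of $O_{k+1}$ and $Y_{k+1}$, given $Y_k$, is at most $n_{k+1}(h_k-h_{k+1})$.

Let $P_k$ be the set of primes $p\nmid M$ in $(2^k,2^{k+1}]$. The residues $u\bmod p$ for $p\in P_k$ are uniform, and they and $Y_k$ are jointly independent. By subadditivity of entropy,
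$$
I_k\ge\sum_{p\in P_k}\big(\log p-\bH(u\bmod p\mid O_{k+1},Y_k)\big).
$$
For $p\in P_k$, the set $J=\{1\le i\le p:T^ix\in B_p\}$ is determined by $O_{k+1}$ and $Y_k$. Its expected size is $p\,\nu(B_p)$. By hypothesis, almost surely $u\not\equiv-i\pmod p$ for every $i\in J$. Therefore
$$
\bH(u\bmod p\mid O_{k+1},Y_k)\le\mathbb{E}\log(p-\#J)\le\log p-\nu(B_p).
$$
It follows that $\sum_{p\in P_k}\nu(B_p)/p\le2^{-k}I_k\le2(L+1)(h_k-h_{k+1})$. The sum over $k$ telescopes.
\end{proof}

\textsc{Proposition~\ref{prop:nil}.} {\it There is a $Q$-periodic sequence $z_j\in Y\cap Z_j$, on which $\phi$ has mean less than $c$, such that $\Lambda(1_{V_0},\dots,1_{V_L})>0$ whenever each $z_j$ is a density point of $V_j\subseteq Z_j$.}
\begin{proof}
\emph{A periodic element.} Since $T^Q$ preserves $Z_0$, there is $\gamma_*\in\Gamma\cap\alpha^QG^0$. We find $\gamma\in\alpha G^0$ with $\gamma^Q=\gamma_*$. Put $N_1=G^0$ and $N_{i+1}=[G,N_i]$. These are connected normal Lie subgroups, and they are eventually trivial. The quotient $N_i/N_{i+1}$ is divisible, and it is central in $G/N_{i+1}$. Start with $\gamma=\alpha$. If $\gamma_*=\gamma^Qn$ with $n\in N_i$, choose $h\in N_i$ with $h^Q\equiv n$ modulo $N_{i+1}$. Then $(\gamma h)^Q\equiv\gamma_*$ modulo $N_{i+1}$. Replacing $\gamma$ by $\gamma h$ and repeating, we obtain the required element.

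\emph{The points $z_j$.} By Birkhoff's theorem, almost every $z\in Z_j$ has two properties: its forward $T^Q$-orbit lies in $Y$, and the averages of $\phi$ along that orbit tend to the mean of $\phi$ on $Z_j$. The map $h\mapsto h\gamma^j\Gamma$ from $G^0$ to $Z_j$ is a local diffeomorphism. So for some $h\in G^0$ all the points $h\gamma^j\Gamma$, $1\le j\le Q$, have both properties. For a suitable $n\ge0$ the points
$$
z_j=\alpha^{Qn}h\gamma^j\Gamma\in Y\cap Z_j
$$
then satisfy $\frac1Q\sum_{j=1}^Q\phi(z_j)<c$. They have period $Q$, because $\gamma^Q\in\Gamma$.

\emph{A formula for $\Lambda$.} Fix $L$. Let $\tilde Z_*$ be the set of points of $\tilde Z$ whose first two coordinates lie in $Z_0$ and $Z_1$. It contains $(z_0,\dots,z_L)$.

We check that $\tilde Z_*$ is connected. The group $G/G^0$ is cyclic, so $G_2=[G,G^0]$, and $G_i$ is connected for all $i\ge2$. Hence the parameters $(\gamma_0,\gamma_1)$ identify $\tilde G/\tilde G^0$ with $(G/G^0)^2$. Under this identification $\tilde G\cap\Gamma^{L+1}$ has image $(\Gamma G^0/G^0)^2$. So the components of $\tilde Z$ are indexed by $(\Z/Q\Z)^2$, and $\tilde Z_*$ is one of them. Let $\tilde m$ be its Haar probability measure.

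By Theorem~\ref{th:HP}, the subgroup $(Q\Z)^2$ acts minimally on $\tilde Z_*$. As $\tilde Z_*$ is connected, each subgroup of finite index also acts minimally, and hence uniquely ergodically. Let $Q\mid W$ and $r\equiv1\pmod Q$. For $z\in Z_0$ the point $(T^{jr}z)_j$ lies in $\tilde Z_*$. For continuous $\phi_j$ we deduce that
$$
\lim_{N\to\infty}\frac1N\sum_{n\le N}\int_{Z_0}\prod_{j=0}^L\phi_j(T^{j(Wn+r)}z)\,dz=\frac1Q\int\phi_0\otimes\dots\otimes\phi_L\,d\tilde m.
$$
Here we used that the integral on the left is unchanged by $z\mapsto T^Qz$, which supplies the average over the first generator of the action. All marginals on both sides are multiples of Haar measure on components of $Z$. So the formula extends to bounded measurable $\phi_j$ by approximation in $L^1$.

Take $\phi_j=1_{V_j}$. In the notation of Theorem~\ref{th:HK}, $I(n)=0$ unless $n\equiv1\pmod Q$. The integers with no prime factor below $y$ form a union of residue classes modulo a multiple of $Q$. For large $y$, a proportion $1/\varphi(Q)$ of them are congruent to $1$ modulo $Q$. Theorem~\ref{th:HK}(iii) therefore gives
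$$
\Lambda(1_{V_0},\dots,1_{V_L})=\frac{\tilde m(V_0\times\dots\times V_L)}{Q\,\varphi(Q)}.
$$

\emph{Positivity.} The $j$th coordinate map $\tilde Z_*\to Z_j$ is smooth. It commutes with the diagonal action of $G^0$, which is transitive on $Z_j$, so it is a submersion. In suitable charts it is a linear projection. Hence $(z_0,\dots,z_L)$ is a density point of the preimage of $V_j$, for every $j$. It is then a density point of the intersection of these preimages, which must have positive measure.
\end{proof}

\textsc{Proposition~\ref{prop:average}.} {\it (i) $\Av_n$ has norm $O(n^{-0.99})$ on functions of mean zero. (ii) If $|S|=\Delta$ and $n=\lceil\Delta^{-2/3}\rceil$, then $n\langle1_S,\Av_n1_S\rangle=o(\Delta)$.}
\begin{proof}
The characters of $K$ are $u\mapsto e(au/q)$ with $(a,q)=1$. Their sum over $a$ is the Ramanujan sum $c_q(u)=\sum_{r\mid q,\ u\in rK}\mu(q/r)\,r$. A character of order $q$ is an eigenfunction of $\Av_n$, with eigenvalue
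$$
\lambda_q=\frac1{n\varphi(q)}\sum_{j=1}^nc_q(j)=\frac1{n\varphi(q)}\sum_{r\mid q}\mu(q/r)\,r\Big\lfloor\frac nr\Big\rfloor.
$$
For $q>1$ we have $\sum_{r\mid q}\mu(q/r)=0$. Also $0\le n-r\lfloor n/r\rfloor\le\min(q,n)$ for $r\mid q$. With $\tau$ the divisor function, this gives
$$
|\lambda_q|\le\frac{\tau(q)\min(q,n)}{n\varphi(q)}\ll\max(q,n)^{-0.99}.
$$
This proves (i).

For (ii), let $m_q$ be the sum of the squared absolute values of the Fourier coefficients of $1_S$ at the characters of order $q$. Then $\sum_qm_q=\Delta$, and we must bound $n\sum_q\lambda_qm_q$. Put $R=n^{1.02}$. The term $q=1$ is $n\Delta^2=o(\Delta)$. The terms $q>R$ contribute $O(nR^{-0.99}\Delta)=o(\Delta)$.

For the remaining terms we use a moment bound for Ramanujan sums, as in Bourgain~\cite{Bourgain}. Put $\kappa=\sum_{q\le R}c_q$. Then $|\kappa(u)|\le R\cdot\#\{r\le R:u\in rK\}$, and so
$$
\|\kappa\|_4^4\le R^4\sum_{r_1,\dots,r_4\le R}\frac1{\operatorname{lcm}(r_1,\dots,r_4)}\le R^4\sum_{k\le R^4}\frac{\tau(k)^4}{k}\ll R^{4.04}.
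$$
By H\"older's inequality,
$$
\sum_{q\le R}m_q=\langle1_S,\kappa*1_S\rangle\le\|\kappa\|_4\,\Delta^{7/4}\ll R^{1.01}\Delta^{7/4}.
$$
The terms $1<q\le R$ therefore contribute $O(n^{0.01}R^{1.01}\Delta^{7/4})=O(\Delta^{1.05})$.
\end{proof}

\end{document}
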